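\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\textup{\theenumi}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Glue}{Glue}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\etale}{\'etale}
\newcommand{\stacks}[1]{\cite[Tag~#1]{stacks}}

\begin{document}

\title{A criterion for algebraicity without finite presentation}
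\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize quasi-separated algebraic stacks, over any ring, by exactness
properties of their functors of points. Unlike in Artin's criterion, the stack
need not be locally of finite presentation and the base need not be noetherian.
We also characterize quasi-compact and quasi-separated algebraic spaces, and
determine when the quotient of a non-flat groupoid is algebraic.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\Lambda$ be a ring and let $F$ be a category fibered in groupoids over
affine $\Lambda$-schemes. A basic problem, going back to
Grothendieck~\cite{grothendieck}, is to recognize from exactness properties of
$A\mapsto F(A)$ whether $F$ is algebraic. When $\Lambda$ is excellent and $F$
is limit preserving, that is, commutes with filtered colimits, the answer is
Artin's criterion~\cite{artin69,artin74,conrad-dejong}. Its later
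versions~\cite{hall,hall-rydh-artin,stacks}, including the derived
ones~\cite{lurie,pridham}, retain limit preservation and a noetherian base.
They build an atlas by algebraizing formal deformations, and they only
recognize stacks that are locally of finite presentation. Our main result
solves the problem for all quasi-separated stacks, with neither hypothesis.

\begin{theoremalpha}\label{T:A}
Let $\Lambda$ be any ring. A category $F$, fibered in groupoids over affine
$\Lambda$-schemes, is a quasi-separated algebraic stack if and only if the
following conditions hold.
\begin{enumerate}
\item\label{A:stack} $F$ is a stack for the \etale{} topology.
\item\label{A:acc} $F$ is accessible: it commutes with $\kappa$-filtered
  colimits for some regular cardinal $\kappa$.
\item\label{A:hom} $F$ is finitely homogeneous.
\item\label{A:ff} The functor $F(\prod_i A_i)\to\prod_i F(A_i)$ is fully
  faithful for every family of $\Lambda$-algebras $A_i$.
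\item\label{A:bdd} Let $x_i\in F(A_i)$ be a family of objects and let
  $p_i\in\Spec A_i$. Suppose that all the points $x_i(p_i)\in|F|$ lie in the
  image of a single morphism $\Spec B\to F$. Then there are \etale{}
  neighborhoods $\Spec A'_i\to\Spec A_i$ of the $p_i$ and an object of
  $F(\prod_i A'_i)$ that restricts to $x_i|_{A'_i}$ for every $i$.
\end{enumerate}
\end{theoremalpha}

Condition~\ref{A:hom} is new, and takes the place of both limit preservation
and the Schlessinger--Rim condition. Consider arbitrary ring homomorphisms
$A\to C\leftarrow B$, objects of $F(A)$ and $F(B)$, and an isomorphism between
them over $C$. In general these do not glue to an object over $A\times_C B$,
even for $F=\PP^1$. We say that $F$ is \emph{finitely homogeneous} if they glue
over
\[
A[t_1,\dots,t_n]\times_C B
\]
for a suitable extension $A[t_1,\dots,t_n]\to C$ of $A\to C$, uniquely up to
adjoining finitely many further variables (Definition~\ref{D:hom}). This
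implies that $F$ is \emph{strongly homogeneous}: it commutes with $A\times_C B$
whenever $A\to C$ is surjective. The two notions agree for limit preserving
$F$. In general the weaker one does not suffice for Theorem~\ref{T:A}
(Remark~\ref{R:finiteness}).

For algebraic spaces the statement is simpler. Bhatt proved that a
quasi-compact and quasi-separated algebraic space commutes with arbitrary
products of rings~\cite[Thm.~1.3]{bhatt}. We obtain a converse.

\begin{theoremalpha}\label{T:B}
A functor from $\Lambda$-algebras to sets is a quasi-compact and
quasi-separated algebraic space if and only if it is an accessible, finitely
homogeneous \etale{} sheaf that commutes with products.
\end{theoremalpha}

In particular, the algebraic spaces of finite presentation over $\Lambda$ are
exactly the \etale{} sheaves that commute with filtered colimits, with products
and with fiber products along surjections.

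The last result concerns quotients. Artin showed that the quotient stack of a
groupoid $R\rightrightarrows U$ is algebraic if the two projections are flat
and locally of finite presentation \cite[Thm.~6.1]{artin74}, \stacks{06DC}. We
give a necessary and sufficient condition, assuming neither.

\begin{theoremalpha}\label{T:C}
Let $R\rightrightarrows U$ be a groupoid in quasi-compact and quasi-separated
algebraic spaces over $\Lambda$. The fppf quotient stack $[U/R]$ is algebraic
if and only if it is finitely homogeneous. If $U$ and $R$ are of finite
presentation over $\Lambda$, then $[U/R]$ is algebraic if and only if it is
strongly homogeneous.
\end{theoremalpha}

All three theorems rest on one construction of an atlas
(Theorem~\ref{T:atlas}). Conditions~\ref{A:acc} and~\ref{A:bdd} provide an
affine scheme $U\to F$ through which all nearby objects factor locally. It has
no reason to be flat or of finite type over $F$. Finite homogeneity produces an
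$n$-parameter family of self-correspondences of $U$ over $F$ which, locally on
$F$, factor through $\Aff^n$. The fixed locus of this family is an algebraic
space. It is locally of finite presentation over $F$, because $f\circ g$ and
$g\circ f$ have isomorphic fixed loci, and the parameters make it smooth over
$F$ at sufficiently many points. This is close in spirit to the
finite-dimensional reductions of Kuranishi~\cite{kuranishi} and
Douady~\cite{douady} in analytic geometry. It uses no obstruction theory and no
approximation theorem.

Homogeneity along nilpotent surjections originates with
Schlessinger~\cite{schlessinger}; see~\cite{wise,hall,hall-rydh-artin}. Gluing
along arbitrary surjections is due to Milnor~\cite{milnor} and
Ferrand~\cite{ferrand} for modules, and was established for algebraic spaces
in~\cite{temkin-tyomkin} and for quasi-separated algebraic stacks
in~\cite{ahhlr}. Commutation with products of modules was used by
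Hall~\cite{hall} to prove openness of versality. The earlier criteria without
limit preservation that we know of concern affine schemes: the adjoint functor
theorem, and de Jong's conditions for a subfunctor of an affine scheme to be a
closed subscheme~\cite{dejong}. Particular moduli stacks that are not locally
of finite presentation have been proved algebraic by showing that they are
affine over algebraic stacks that are~\cite{hall-rydh-hilbert,rydh}.

Theorem~\ref{T:A} does not replace Artin's criterion where the latter applies.
His conditions involve only noetherian rings and are often easier to check, and
we do not deduce his theorem from ours.

\subsection*{Conventions}
Rings are $\Lambda$-algebras unless another base ring is indicated, families
are indexed by sets, and the groupoids $F(A)$ are essentially small. Algebraic
spaces and stacks are as in~\cite{stacks}. An algebraic stack is
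quasi-separated if its diagonal is quasi-compact and quasi-separated. We write
$|F|$ for the class of field-valued points of $F$, modulo isomorphism over a
common extension field. An \etale{} neighborhood of a point is an \etale{}
morphism whose image contains that point. An \etale{} stack on affine schemes
extends canonically to algebraic spaces, and we use the same notation for the
extension.

\section{Finite homogeneity}

In this section we define the gluing conditions of the introduction and record
their formal properties.

By a \emph{diagram} we mean a diagram of rings $D=(A\to C\leftarrow B)$. We
write $P=A\times_C B$ for its limit. A \emph{gluing datum} for $F$ on $D$ is an
object $\xi$ of the $2$-fiber product
\[
F(D)=F(A)\times_{F(C)}F(B).
\]
A \emph{gluing} of $\xi$ is an object of $F(P)$ together with an isomorphism
between its image in $F(D)$ and $\xi$. The gluings form a groupoid
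$\Glue_F(\xi)$, which is functorial in $D$ and in $F$. A groupoid is
\emph{contractible} if it is equivalent to a point. If $F$ is an affine scheme,
then every $\Glue_F(\xi)$ is contractible.

For a subset $I\subseteq C$, let $A[I]$ be the polynomial ring over $A$ in
variables $t_c$, $c\in I$, mapping to $C$ by $t_c\mapsto c$. Let
$D_I=(A[I]\to C\leftarrow B)$ and let $\xi_I\in F(D_I)$ be the image of $\xi$.
The diagram $D_C$ is the filtered colimit of the $D_I$ with $I$ finite, and
$A[C]\to C$ is surjective.

\begin{definition}\label{D:hom}
We say that $F$ is
\begin{itemize}
\item \emph{strongly homogeneous} if $\Glue_F(\xi)$ is contractible for every
  gluing datum $\xi$ on a diagram in which $A\to C$ is surjective;
\item \emph{finitely homogeneous} if the filtered colimit
  \[
  \varinjlim_{I\subseteq C\text{ finite}}\Glue_F(\xi_I)
  \]
  is contractible for every gluing datum $\xi$ on every diagram.
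\end{itemize}
\end{definition}

Morphisms of gluings are themselves gluings. Indeed, let
$x,x'\in F(\Lambda')$ and let $D$ be a diagram of $\Lambda'$-algebras. A gluing
datum $\eta$ on $D$ for the functor $\Isom(x,x')$ on $\Lambda'$-algebras is an
isomorphism between the images of $x$ and $x'$ in $F(D)$. It makes $x|_P$ and
$x'|_P$ into gluings $g$ and $g'$ of the same datum $\xi$, and
\begin{equation}\label{E:isom}
\Glue_{\Isom(x,x')}(\eta)=\Hom_{\Glue_F(\xi)}(g,g').
\end{equation}
Every pair of gluings of a datum arises in this way, with $\Lambda'=P$.

If $P\to P'$ is flat, then the diagram $D\otimes_P P'$ has limit $P'$.
Consequently, if $F$ is an \etale{} stack, then
$P'\mapsto\Glue_F(\xi\otimes_P P')$ is a stack on the affine \etale{} site of
$\Spec P$.

\begin{lemma}\label{L:formal}
Let $F$ and $G$ be categories fibered in groupoids over affine
$\Lambda$-schemes.
\begin{enumerate}
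\item\label{F:isom} If $F$ is finitely homogeneous, then so is $\Isom(x,x')$
  for all $x,x'\in F(\Lambda')$.
\item\label{F:affine} If $F\to G$ is affine and $G$ is finitely homogeneous,
  then so is $F$.
\item\label{F:strong} If $F$ is finitely homogeneous, then it is strongly
  homogeneous.
\item\label{F:lp} If $F$ is limit preserving and strongly homogeneous, then it
  is finitely homogeneous.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~\ref{F:isom} follows from~\eqref{E:isom}, applied to the diagrams $D_I$.

For~\ref{F:affine}, let $\xi\in F(D)$ have image $\bar\xi\in G(D)$. The fiber
of $\Glue_F(\xi)\to\Glue_G(\bar\xi)$ over a gluing $\Spec P\to G$ is the
groupoid of gluings of a datum for the affine scheme $F\times_G\Spec P$. It is
contractible, so this functor is an equivalence.

For~\ref{F:strong}, choose a set-theoretic section $\sigma$ of the surjection
$A\to C$. The homomorphisms $A[I]\to A$, $t_c\mapsto\sigma(c)$, give compatible
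retractions of $D\to D_I$. Hence $\Glue_F(\xi)$ is a retract of the
contractible groupoid $\varinjlim_I\Glue_F(\xi_I)$.

Finally, filtered colimits commute with fiber products, of rings and of
groupoids. If $F$ is limit preserving, it follows that
$\varinjlim_I\Glue_F(\xi_I)\simeq\Glue_F(\xi_C)$. This proves~\ref{F:lp}.
\end{proof}

\section{Exactness of algebraic stacks}

In this section we show that the conditions of Theorem~\ref{T:A} are necessary.

\begin{theorem}\label{T:necessary}
A quasi-separated algebraic stack $X$ over $\Lambda$ satisfies
conditions~\ref{A:stack}--\ref{A:bdd} of Theorem~\ref{T:A}.
\end{theorem}

We will use two theorems of Bhatt~\cite[Thms.~1.1 and~1.3]{bhatt}. For a
quasi-compact and quasi-separated algebraic space $Y$, they state that
\begin{equation}\label{E:bhatt}
Y(A)=\varprojlim_m Y(A/J^m)
\qquad\text{and}\qquad
Y\Bigl(\prod_i A_i\Bigr)=\prod_i Y(A_i)
\end{equation}
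for every $J$-adically complete ring $A$ and every family of rings $A_i$. We
also need two lemmas. The first says that the groupoids of gluings for an
algebraic stack commute with filtered colimits, even when the stack itself does
not.

\begin{lemma}\label{L:continuity}
Let $X$ be an algebraic stack. Let $(D_\lambda)_{\lambda\geq0}$ be a directed
system of diagrams with colimit $D$, and let $\xi_0\in X(D_0)$ have images
$\xi_\lambda\in X(D_\lambda)$ and $\xi\in X(D)$. Then
\[
\varinjlim_\lambda\Glue_X(\xi_\lambda)\to\Glue_X(\xi)
\]
is an equivalence.
\end{lemma}

\begin{proof}
We treat in turn, over all base rings, the following four classes: affine
schemes, separated algebraic spaces, algebraic spaces and algebraic stacks. For
affine schemes both sides are contractible. If $X$ is in one of the other
classes, then its $\Isom$-spaces are in the preceding class. By~\eqref{E:isom},
we may therefore assume that the functor is fully faithful for every system of
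diagrams.

Let $g\in\Glue_X(\xi)$. Choose a smooth morphism $V\to X$, with $V$ affine, and
a faithfully flat \etale{} homomorphism $P\to P'$ such that $g|_{P'}$ lifts to
$V$. Since $P=\varinjlim P_\lambda$, this covering is induced from compatible
\etale{} coverings $P_\lambda\to P'_\lambda$ for large $\lambda$. Suppose that
$g|_{P'}$ comes from a gluing of $\xi_\lambda\otimes P'_\lambda$. By full
faithfulness over the double and triple tensor products of $P'_\lambda$, its
descent datum is then defined and satisfies the cocycle condition at a finite
stage. Thus $g$ comes from a finite stage by \etale{} descent. We may
consequently assume that $g$ lifts to a point $v\in V(P)$.

The datum $\xi_0$ defines algebraic spaces $V_A=V\times_X\Spec A_0$,
$V_B=V\times_X\Spec B_0$ and $V_C=V\times_X\Spec C_0$, smooth over $A_0$, $B_0$
and $C_0$. The fiber of $V(D_\lambda)\to X(D_\lambda)$ over $\xi_\lambda$ is
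the set
\[
L_\lambda=V_A(A_\lambda)\times_{V_C(C_\lambda)}V_B(B_\lambda),
\]
where points are taken over $A_0$, $B_0$ and $C_0$. The three spaces are
locally of finite presentation, so $\varinjlim L_\lambda$ is the fiber of
$V(D)\to X(D)$ over $\xi$. The element of this fiber defined by $v$ thus comes
from some $v_\lambda\in L_\lambda$. Since $V$ is affine, we have
$V(D_\lambda)=V(P_\lambda)$ and $V(D)=V(P)$. Hence $v_\lambda$ defines a gluing
of $\xi_\lambda$ that maps to $g$.
\end{proof}

The second lemma is known, cf.~\cite[\S6.1]{cesnavicius}. We include the short
proof.

\begin{lemma}\label{L:hensel}
Let $(A,J)$ be a henselian pair and let $Y$ be a smooth, quasi-compact and
quasi-separated algebraic space over $A$. Then every section of $Y$ over $A/J$
extends to a section over $A$.
\end{lemma}

\begin{proof}
The pair is a filtered colimit of henselizations of pairs of finite type over
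$\mathbb{Z}$. As $Y$ is of finite presentation, we may assume that $(A,J)$ is
such a henselization. By smoothness, the section extends compatibly to all
$A/J^m$, and hence to the completion $\widehat{A}$ by~\eqref{E:bhatt}. This
point of $Y$ is induced from a point with values in a finitely presented
$A$-algebra $A'$, along a homomorphism $A'\to\widehat{A}$. By Artin--Popescu
approximation for henselian pairs \stacks{0AH5}, there is an $A$-algebra
homomorphism $A'\to A$ that agrees with it modulo $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:necessary}]
Condition~\ref{A:stack} is clear. For~\ref{A:acc}, let $\kappa$ be an
uncountable regular cardinal that exceeds the cardinality of the coordinate
ring of every affine scheme smooth over $X$. These affine schemes commute with
$\kappa$-filtered colimits. Let $X'$ be either $X$ or an algebraic space smooth
over $X$. \'Etale-locally, every object of $X'$ lifts to an affine scheme $V$
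that is smooth over $X'$, and the isomorphisms between two lifted objects form
a fiber of $V\times_{X'}V'\to V\times V'$. Since \etale{} coverings descend
along filtered colimits, $X'$ commutes with $\kappa$-filtered colimits as soon
as all the $V\times_{X'}V'$ do. Passing through the four classes in the proof
of Lemma~\ref{L:continuity}, we obtain~\ref{A:acc}.

Next we show that $X$ is strongly homogeneous, as was also proved
in~\cite{ahhlr}. Let $\xi$ be a gluing datum on a diagram with $A\to C$
surjective. By Lemma~\ref{L:continuity}, the stalks of the \etale{} stack
$P'\mapsto\Glue_X(\xi\otimes_P P')$ are its values on the strict henselizations
of $P$. It is enough to show that the stalks are contractible, so we may assume
that $P$ is strictly henselian and local. The $\Isom$-spaces of a
quasi-separated algebraic stack are quasi-separated. Applying~\eqref{E:isom}
twice, we are reduced to showing that $\Glue_X(\xi)$ is non-empty, for every
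quasi-separated $X$ over every base ring.

If $B=0$, then $P=A$ and there is nothing to prove. Otherwise $B=P/J$ for a
proper ideal $J$, so $B$ is strictly henselian and $(P,J)$ is a henselian pair.
The homomorphism $P\to A$ identifies $J$ with the kernel of $A\to C$. Whether a
pair is henselian depends only on the ideal, viewed as a non-unital ring
\stacks{09XI}. Hence $(A,J)$ is henselian. Lift $\Spec B\to X$ to an affine
scheme $V$ that is smooth over $X$. The gluing datum turns this lift into a
section over $C=A/J$ of the smooth, quasi-compact and quasi-separated algebraic
space $V\times_X\Spec A$. By Lemma~\ref{L:hensel} the section extends to $A$.
We obtain a lift of $\xi$ to $V(D)=V(P)$, and so a gluing of $\xi$.

Now let $\xi$ be any gluing datum. Lemma~\ref{L:continuity} gives
$\varinjlim_I\Glue_X(\xi_I)\simeq\Glue_X(\xi_C)$, which is contractible by what
we just proved. This is~\ref{A:hom}.

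Condition~\ref{A:ff} is the second formula of~\eqref{E:bhatt} for the
$\Isom$-spaces of $X$. For~\ref{A:bdd}, choose an affine scheme $V$, smooth
over $X$, whose image contains that of $\Spec B$. The smooth morphism
$V\times_X\Spec A_i\to\Spec A_i$ has $p_i$ in its image, so it has a section
over an \etale{} neighborhood $\Spec A'_i$ of $p_i$. These sections give a
point of $\prod_i V(A'_i)=V(\prod_i A'_i)$, whose image in $X$ is the required
object.
\end{proof}

\begin{remark}[Weil restrictions]
Lemma~\ref{L:formal} shows that a stack is finitely homogeneous if it is affine
over a limit preserving and strongly homogeneous stack. The latter need not be
algebraic. For example, let $f\colon Z\to\Spec\Lambda$ be a proper and flat
algebraic space of finite presentation, and let $X$ be a quasi-compact and
quasi-separated algebraic stack over $Z$. There is an affine morphism
$X\to X_0$ with $X_0$ of finite presentation over
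$Z$~\cite[Cor.~C]{rydh}. The Weil restriction $f_*X_0$ is limit preserving. It
is strongly homogeneous, by Theorem~\ref{T:necessary} applied over the affine
\etale{} charts of $Z$, which are flat over $\Lambda$. The morphism
$f_*X\to f_*X_0$ is affine, because the Weil restriction of an affine morphism
along a proper and flat morphism of finite presentation is
affine~\cite[Thm.~2.3(i)]{hall-rydh-hilbert}. Thus $f_*X$ is finitely
homogeneous, whatever the stabilizers of $X$ are.
\end{remark}

\section{Atlases as fixed loci}

In this section we construct atlases. We treat the \etale{} and the fppf
topology together, and let $\tau$ denote either one. A \emph{$\tau$-morphism}
is an \etale{} morphism in the first case. In the second case it is a morphism
that is flat, locally of finite presentation and locally quasi-finite. Both
classes are stable under composition and base change.

Let $F$ be an \etale{} stack. An \emph{$F$-space} is an algebraic space with a
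morphism to $F$. An \emph{$F$-morphism} is a morphism of algebraic spaces
together with a $2$-isomorphism over $F$. These form an ordinary category, in
which equality of morphisms includes equality of the $2$-isomorphisms. If the
diagonal of $F$ is representable, then this category has fiber products and
binary products $X\times_F X'$, and hence equalizers. For a scheme $T\to F$,
the functor $X\mapsto X_T=X\times_F T$ to algebraic spaces over $T$ preserves
all of these. We will describe such limits by equations on functorial points.

\begin{definition}
Let $U$ and $Z$ be affine $F$-schemes. We say that $U$ \emph{absorbs} $Z$ if
the following holds for every affine $F$-scheme $T$ and every $t\in T$ that
maps into the image of $|Z|\to|F|$: there exist a $\tau$-morphism $T'\to T$
with $t$ in its image and an $F$-morphism $T'\to U$.
\end{definition}

\begin{theorem}\label{T:atlas}
Let $F$ be an \etale{} stack whose diagonal is representable by algebraic
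spaces and quasi-compact. Assume that
\begin{itemize}
\item[(a)] for every gluing datum $\xi$ there is a finite set $I$ such that
  $\xi_I$ has a gluing;
\item[(b)] every affine $F$-scheme is absorbed by some affine $F$-scheme.
\end{itemize}
Then for every affine $F$-scheme $Z$ there is an $F$-space $V^\circ$, whose
image in $|F|$ contains that of $Z$, such that $V^\circ\to F$ is smooth in the
\etale{} case, and flat and locally of finite presentation in the fppf case.
\end{theorem}

\begin{proof}
\emph{Step 1: the fixed locus.}
Choose affine $F$-schemes $U$ and $Y$ such that $U$ absorbs $Z$ and $Y$ absorbs
$U$. After replacing $Y$ with $Y\amalg U$, we have an $F$-morphism
$j\colon U\to Y$. The algebraic space $Y\times_F U$ is quasi-compact, so there
are an affine scheme $W$ and an \etale{} surjection
\[
(a,b)\colon W\to Y\times_F U.
\]
This is a gluing datum on the diagram
$\Gamma(\mathcal{O}_Y)\to\Gamma(\mathcal{O}_W)\leftarrow\Gamma(\mathcal{O}_U)$.
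Choose $I$ as in~(a), let $n$ be its cardinality, and let
$c\colon W\to\Aff^n$ be the morphism given by its elements. A gluing gives an
affine $F$-scheme $H$ and $F$-morphisms
\[
\psi\colon Y\times\Aff^n\to H,\qquad \varphi\colon U\to H
\]
such that
\begin{equation}\label{E:key}
\psi\bigl(a(w),c(w)\bigr)=\varphi\bigl(b(w)\bigr)
\end{equation}
as $F$-morphisms $W\to H$. Here $Y\times\Aff^n$ maps to $F$ through $Y$.

Since $U$ absorbs $Z$, there are a scheme $H'$, a $\tau$-morphism
$e\colon H'\to H$ and an $F$-morphism $r\colon H'\to U$ such that the image of
$e$ contains every point of $H$ lying over the image of $Z$. Let $V$ be the
$F$-space of triples
\[
(h_1,h_2,x)\in(H'\times_F H')\times\Aff^n
\]
that satisfy
\begin{equation}\label{E:V}
e(h_2)=\varphi\bigl(r(h_1)\bigr),\qquad
e(h_1)=\psi\bigl(jr(h_2),x\bigr).
\end{equation}
It is an equalizer of $F$-morphisms, so it is an algebraic space. We will find
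$V^\circ$ as an open subspace of $V$.

\smallskip
\emph{Step 2: local structure of $V\to F$.}
Let $T$ be an affine $F$-scheme, and suppose first that $Y_T\to T$ has a
section $y$. Let $W_y$ be the fiber of $a\colon W_T\to Y_T$ over $y$. Since
$(Y\times_F U)_T=Y_T\times_T U_T$, the morphism $b\colon W_y\to U_T$ is
\etale{} and surjective. Hence
\[
V'=\bigl\{(h_1,h_2,x,w)\in V_T\times_T W_y \;:\; b(w)=r(h_1)\bigr\}
\]
is an \etale{} covering of $V_T$. Let $Q$ be the algebraic space of tuples
\[
(z,x,h_2,h_1,w)\in\Aff^n_T\times_T\Aff^n_T\times_T H'_T\times_T H'_T
\times_T W_y
\]
that satisfy
\[
e(h_2)=\psi(y,z),\qquad e(h_1)=\psi\bigl(jr(h_2),x\bigr),\qquad b(w)=r(h_1).
\]
Forgetting $w$, then $h_1$, and then $h_2$, we see that
$(z,x)\colon Q\to\Aff^{2n}_T$ is a composition of base changes of $b$, $e$ and
$e$. It is therefore a $\tau$-morphism. If $w\in W_y$ satisfies $b(w)=r(h_1)$,
then~\eqref{E:key} gives $\varphi(r(h_1))=\psi(y,c(w))$. Comparing
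with~\eqref{E:V}, we conclude that
\begin{equation}\label{E:local}
V'\cong\{z-c(w)=0\}\subseteq Q.
\end{equation}
Thus $V'$ is the zero locus of $n$ functions on $Q$. In particular, $V_T\to T$
is locally of finite presentation.

Now let $T$ be an arbitrary affine $F$-scheme. There is an $F$-morphism
$V\to U$, so the image of $V_T\to T$ lies over the image of $U$. As $Y$ absorbs
$U$, that image is covered by $\tau$-morphisms $T'\to T$ such that
$Y_{T'}\to T'$ has a section. By descent, $V\to F$ is locally of finite
presentation. In the same way, smoothness and flatness over $F$ of an open
subspace of $V$ can be tested on the spaces~\eqref{E:local}.

\smallskip
\emph{Step 3: the open subspace $V^\circ$.}
A geometric point $v\colon\Spec k\to V$ defines a $k$-point of the fiber
$V\times_F\Spec k$, which is locally of finite type over $k$. In the \etale{}
case, let $d(v)$ be the dimension of the tangent space of the fiber at this
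point. In the fppf case, let $d(v)$ be the dimension of the fiber at this
point. These fibers are also the geometric fibers of the morphism of algebraic
spaces $V\times_F V\to V$, pointed by the diagonal section. Hence $d$ is an
upper semicontinuous function on $|V|$. Let $V^\circ\subseteq V$ be the open
subspace where $d\leq n$.

Consider a point of~\eqref{E:local} that lies over $V^\circ$. In the \etale{}
case, $Q\to T$ is smooth of relative dimension $2n$. Since $d\leq n$, the
relative differentials of the $n$ equations are linearly independent at this
point, so $V'\to T$ is smooth there. In the fppf case, $Q\to T$ is flat and
locally of finite presentation, with Cohen--Macaulay fibers of pure dimension
$2n$. Since $d\leq n$, the $n$ equations form a regular sequence in the local
ring of the fiber, so $V'\to T$ is flat at this
point~\cite[11.3.8]{ega}. Thus $V^\circ\to F$ is smooth in the first case and
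flat in the second.

\smallskip
\emph{Step 4: the image of $V^\circ$.}
Let $\Spec k\to Z$ be a geometric point. We indicate base change along
$\Spec k\to F$ by a subscript $k$. Since $U$ absorbs $Z$, there is a point
$u\in U_k(k)$. By the choice of $e$, the $\tau$-morphism
$e\colon H'_k\to H_k$ is surjective. The morphism
$(a,b)\colon W_k\to Y_k\times_k U_k$ is \etale{} and surjective. Let
\[
V''=\bigl\{(h_1,h_2,x,w)\in V_k\times_k W_k \;:\;
a(w)=jr(h_2),\ b(w)=u\bigr\}.
\]
This space is \etale{} over $V_k$. Let $N\subseteq V''$ be the zero locus of
the $n$ functions $x-c(w)$. If $a(w)=jr(h_2)$, $b(w)=u$ and $x=c(w)$,
then~\eqref{E:key} gives $\psi(jr(h_2),x)=\varphi(u)$. Hence $N$ is the space
of triples $(h_1,h_2,w)\in H'_k\times_k H'_k\times_k W_k$ that satisfy
\[
e(h_1)=\varphi(u),\qquad e(h_2)=\varphi\bigl(r(h_1)\bigr),\qquad
(a,b)(w)=\bigl(jr(h_2),u\bigr).
\]
Forgetting $w$, then $h_2$, and then $h_1$, we see that $N\to\Spec k$ is a
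composition of base changes of $(a,b)$, $e$ and $e$. It is therefore a
surjective $\tau$-morphism. So $N$ has a $k$-point, and $N$ is \etale{} over
$k$ in the \etale{} case and zero-dimensional in the fppf case. Since $N$ is
cut out of $V''$ by $n$ equations, the image $v$ of this point in $V$ has
$d(v)\leq n$. Thus $v$ is a point of $V^\circ$ over the given point of $F$.
\end{proof}

\section{Criteria for algebraicity}

In this section we deduce the three theorems of the introduction and comment on
their hypotheses. We start with the case where the diagonal is already known to
be representable.

\begin{proposition}\label{P:diagonal}
Let $F$ satisfy conditions~\ref{A:stack}, \ref{A:acc}, \ref{A:hom}
and~\ref{A:bdd} of Theorem~\ref{T:A}. If the diagonal of $F$ is representable
by algebraic spaces and quasi-compact, then $F$ is an algebraic stack. If
moreover $F$ commutes with products, then $F$ is quasi-compact.
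\end{proposition}

\begin{proof}
Every ring is a $\kappa$-filtered colimit of $\kappa$-presentable rings, and
these form a set up to isomorphism. By~\ref{A:acc}, there is thus a set of
affine $F$-schemes $Z_\alpha$ such that every affine $F$-scheme has an
$F$-morphism to some $Z_\alpha$.

We check the hypotheses of Theorem~\ref{T:atlas} for the \etale{} topology.
Hypothesis~(a) is part of~\ref{A:hom}. For~(b), let $Z$ be an affine
$F$-scheme. Apply~\ref{A:bdd} to the family of all pairs $(Z_\alpha,p)$ such
that $p\in Z_\alpha$ lies over the image of $Z$. We obtain an affine $F$-scheme
$U$ and, for each pair, an $F$-morphism to $U$ from an \etale{} neighborhood of
$p$. Pulling these neighborhoods back along $F$-morphisms $T\to Z_\alpha$ shows
that $U$ absorbs $Z$.

Theorem~\ref{T:atlas} now gives, for each $\alpha$, a smooth morphism
$V^\circ_\alpha\to F$ whose image contains that of $Z_\alpha$. Their disjoint
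union is smooth and surjective over $F$. An \etale{} stack with representable
diagonal and such a presentation is algebraic \stacks{076V}. If $F$ commutes
with products, then all the $Z_\alpha$ map to a single affine $F$-scheme, which
surjects onto $F$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:A} and~\ref{T:B}]
The conditions are necessary by Theorem~\ref{T:necessary} and~\eqref{E:bhatt}.

Let $F$ be a functor that satisfies the conditions of Theorem~\ref{T:B}.
Commutation with products implies~\ref{A:bdd}. For $x,x'\in F(\Lambda')$, the
subfunctor $E=\Isom(x,x')$ of $\Spec\Lambda'$ is an accessible \etale{} sheaf
on $\Lambda'$-algebras that commutes with products. It is finitely homogeneous
by Lemma~\ref{L:formal}\ref{F:isom}, and its diagonal over $\Lambda'$ is an
isomorphism. By Proposition~\ref{P:diagonal} it is a quasi-compact algebraic
stack, and hence a quasi-compact algebraic space \stacks{04SZ}. So the diagonal
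of $F$ is representable and quasi-compact. Applying the proposition to $F$, we
find that $F$ is a quasi-compact and quasi-separated algebraic space. This
proves Theorem~\ref{T:B}.

Now let $F$ satisfy the conditions of Theorem~\ref{T:A} and let
$x,x'\in F(\Lambda')$. The functor $\Isom(x,x')$ is an accessible \etale{}
sheaf by~\ref{A:stack} and~\ref{A:acc}. It commutes with products
by~\ref{A:ff} and is finitely homogeneous by
Lemma~\ref{L:formal}\ref{F:isom}. By Theorem~\ref{T:B}, it is a quasi-compact
and quasi-separated algebraic space. Proposition~\ref{P:diagonal} then shows
that $F$ is a quasi-separated algebraic stack.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:C}]
Let $F=[U/R]$. Every $\Isom$-sheaf of $F$ is, fppf-locally on its base, a
pull-back of $R\to U\times U$. By fppf descent of algebraic spaces
\stacks{04SK}, the diagonal of $F$ is representable, quasi-compact and
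quasi-separated. If $F$ is algebraic, it is therefore finitely homogeneous by
Theorem~\ref{T:necessary}.

Conversely, assume that $F$ is finitely homogeneous. Let $Z\to U$ be an
\etale{} surjection with $Z$ affine. Every affine $F$-scheme lifts to $Z$ after
an fppf covering, which can be refined to a locally quasi-finite
one~\cite[17.16.2]{ega}. Hence $Z$ absorbs every affine $F$-scheme for the fppf
topology. By Theorem~\ref{T:atlas}, there is an algebraic space $V^\circ$ that
is flat, locally of finite presentation and surjective over $F$. An fppf stack
with such a representable covering is algebraic, by Artin's theorem
\stacks{06DC}.

If $U$ and $R$ are of finite presentation, then $F$ is limit preserving, since
fppf coverings descend along filtered colimits. The last assertion now follows
from Lemma~\ref{L:formal}\ref{F:strong}--\ref{F:lp}.
\end{proof}

\begin{remark}[Finiteness]\label{R:finiteness}
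Strong homogeneity cannot replace finite homogeneity in Theorems~\ref{T:A}
and~\ref{T:B}. Let $k$ be a field and let $F$ be the product of countably many
copies of the functor $\PP^1_k$. This is an accessible and strongly homogeneous
\etale{} sheaf that commutes with products. Consider the diagram
\[
A=k[x_1,x_2,\dots]\longrightarrow C=k[x_1^{\pm1},x_2^{\pm1},\dots]
\longleftarrow B=k[x_1^{-1},x_2^{-1},\dots]
\]
and the gluing datum $\xi$ given by the points $(x_i:1)$ over $A$ and
$(1:x_i^{-1})$ over $B$. A finite subset $I\subseteq C$ involves only
$x_1,\dots,x_m$ for some $m$. The image of $A[I]\times_C B\to B$ then lies in
$k[x_1^{-1},\dots,x_m^{-1}]$, and the point $(1:x_{m+1}^{-1})$ is not defined
over this subring. So no $\xi_I$ has a gluing, and $F$ is not a quasi-separated
algebraic space.
\end{remark}

\begin{remark}[Effectivity]
Condition~\ref{A:bdd} can be stated as an effectivity condition for extensions
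of a fixed object. Namely, Theorem~\ref{T:A} remains true if~\ref{A:bdd} is
replaced with:
\begin{itemize}
\item[(v$'$)] For every $y\in F(B)$ there is an \etale{} covering $B\to B'$
  with the following property. Given surjections $E_i\to B'$ and objects
  $z_i\in F(E_i)$ that extend $y|_{B'}$, there are factorizations
  $E_i\to E'_i\to B'$, with $E_i\to E'_i$ \etale{}, and an object over the
  fiber product of all the $E'_i$ over $B'$ that restricts to $z_i|_{E'_i}$ for
  every $i$.
\end{itemize}
To see that (v$'$) is necessary, choose $B'$ such that $y|_{B'}$ lifts to an
affine scheme $V$ that is smooth over $F$. By Lemma~\ref{L:hensel}, this lift
extends to a lift of $z_i$ over the henselization of $E_i$ along $B'$, and
hence over some $E'_i$. As $V$ is affine, these lifts define a point of $V$
with values in the fiber product.

Conversely, assume~\ref{A:hom} and (v$'$), and let $x_i$, $p_i$ and
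$y\in F(B)$ be as in~\ref{A:bdd}. There are fields $K_i$ and diagrams
$A_i\to K_i\leftarrow B'$, where the first map has kernel $p_i$, on which $x_i$
and $y|_{B'}$ form a gluing datum. By strong homogeneity we obtain objects
$z_i$ over $E_i=A_i[K_i]\times_{K_i}B'$ that extend $y|_{B'}$. Let $E'_i$ be as
in (v$'$). The \etale{} $A_i[K_i]$-algebra $E'_i\otimes_{E_i}A_i[K_i]$ maps to
$K_i$. It is defined over finitely many of the variables, so it is a polynomial
ring over a smooth $A_i$-algebra that has a point above $p_i$. It therefore has
an $A_i$-algebra homomorphism to an \etale{} neighborhood $A'_i$ of $p_i$. The
resulting homomorphisms $E'_i\to A'_i$ carry $z_i$ to $x_i|_{A'_i}$,
and~\ref{A:bdd} follows.
\end{remark}

\begin{remark}[Versality]
Condition~\ref{A:bdd} accounts for two of Artin's axioms: effectivity of formal
deformations and openness of versality. Consider the ind-schemes
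\[
\varinjlim_m\Spec\mathbb{C}[x]/(x^m)
\qquad\text{and}\qquad
\varinjlim_m\Spec\mathbb{C}[x,y]/\bigl(y(x-1)\cdots(x-m)\bigr),
\]
which are standard examples of the failure of these two axioms. Both are limit
preserving subsheaves of an affine scheme that commute with fiber products, so
they satisfy~\ref{A:stack}--\ref{A:ff}. The first violates~\ref{A:bdd} for the
family $\Spec\mathbb{C}[x]/(x^i)$. The second violates it for the lines $x=i$,
marked at the points where they meet the line $y=0$.
\end{remark}

\begin{thebibliography}{AHHR24}

\bibitem[AHHR24]{ahhlr}
J.~Alper, J.~Hall, D.~Halpern-Leistner and D.~Rydh, \emph{Artin algebraization
for pairs with applications to the local structure of stacks and Ferrand
pushouts}, Forum Math. Sigma \textbf{12} (2024), e20.

\bibitem[Art69]{artin69}
M.~Artin, \emph{Algebraization of formal moduli. I}, Global Analysis (Papers in
Honor of K.~Kodaira), Univ. Tokyo Press, 1969, 21--71.

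\bibitem[Art74]{artin74}
M.~Artin, \emph{Versal deformations and algebraic stacks}, Invent. Math.
\textbf{27} (1974), 165--189.

\bibitem[Bha16]{bhatt}
B.~Bhatt, \emph{Algebraization and Tannaka duality}, Camb. J. Math. \textbf{4}
(2016), 403--461.

\bibitem[\v{C}es22]{cesnavicius}
K.~\v{C}esnavi\v{c}ius, \emph{Problems about torsors over regular rings}, Acta
Math. Vietnam. \textbf{47} (2022), 39--107.

\bibitem[CJ02]{conrad-dejong}
B.~Conrad and A.~J. de~Jong, \emph{Approximation of versal deformations},
J.~Algebra \textbf{255} (2002), 489--515.

\bibitem[Dou66]{douady}
A.~Douady, \emph{Le probl\`eme des modules pour les sous-espaces analytiques
compacts d'un espace analytique donn\'e}, Ann. Inst. Fourier \textbf{16}
(1966), 1--95.

\bibitem[EGA~IV]{ega}
A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique. IV}, Publ.
Math. IH\'ES \textbf{20}, \textbf{24}, \textbf{28}, \textbf{32} (1964--1967).

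\bibitem[Fer03]{ferrand}
D.~Ferrand, \emph{Conducteur, descente et pincement}, Bull. Soc. Math. France
\textbf{131} (2003), 553--585.

\bibitem[Gro60]{grothendieck}
A.~Grothendieck, \emph{Technique de descente et th\'eor\`emes d'existence en
g\'eom\'etrie alg\'ebrique. II. Le th\'eor\`eme d'existence en th\'eorie
formelle des modules}, S\'eminaire Bourbaki, Exp.~195, 1960.

\bibitem[Hal17]{hall}
J.~Hall, \emph{Openness of versality via coherent functors}, J. Reine Angew.
Math. \textbf{722} (2017), 137--182.

\bibitem[HR15]{hall-rydh-hilbert}
J.~Hall and D.~Rydh, \emph{General Hilbert stacks and Quot schemes}, Michigan
Math. J. \textbf{64} (2015), 335--347.

\bibitem[HR19]{hall-rydh-artin}
J.~Hall and D.~Rydh, \emph{Artin's criteria for algebraicity revisited},
Algebra Number Theory \textbf{13} (2019), 749--796.

\bibitem[Jon16]{dejong}
A.~J. de~Jong, \emph{Challenge accepted}, Stacks Project Blog, October 2016,
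\url{https://www.math.columbia.edu/~dejong/wordpress/?p=4149}.

\bibitem[Kur62]{kuranishi}
M.~Kuranishi, \emph{On the locally complete families of complex analytic
structures}, Ann. of Math. (2) \textbf{75} (1962), 536--577.

\bibitem[Lur04]{lurie}
J.~Lurie, \emph{Derived algebraic geometry}, Ph.D. thesis, MIT, 2004.

\bibitem[Mil71]{milnor}
J.~Milnor, \emph{Introduction to algebraic $K$-theory}, Ann. of Math. Stud.
\textbf{72}, Princeton Univ. Press, 1971.

\bibitem[Pri12]{pridham}
J.~P. Pridham, \emph{Representability of derived stacks}, J. K-Theory
\textbf{10} (2012), 413--453.

\bibitem[Ryd23]{rydh}
D.~Rydh, \emph{Absolute noetherian approximation of algebraic stacks},
preprint, 2023, arXiv:2311.09208.

\bibitem[Sch68]{schlessinger}
M.~Schlessinger, \emph{Functors of Artin rings}, Trans. Amer. Math. Soc.
\textbf{130} (1968), 208--222.

\bibitem[Stacks]{stacks}
The Stacks Project Authors, \emph{The Stacks Project},
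\url{https://stacks.math.columbia.edu}.

\bibitem[TT16]{temkin-tyomkin}
M.~Temkin and I.~Tyomkin, \emph{Ferrand pushouts for algebraic spaces}, Eur. J.
Math. \textbf{2} (2016), 960--983.

\bibitem[Wis11]{wise}
J.~Wise, \emph{Obstruction theories and virtual fundamental classes}, preprint,
2011, arXiv:1111.4200.

\end{thebibliography}

\end{document}
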